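# The $\mathbf a$-function of a convolution algebra and non-abelian Weil bounds

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $\mathbf F_q$ be a finite field of characteristic $p$ and let $G$ be an algebraic group over it, with identity component $G^0$. We assume neither that $G$ is connected nor that it is reductive. Representations of finite groups are complex and unitary, and $\|\cdot\|$ is the operator norm.

In [L4, §36] Lusztig makes a Grothendieck group of mixed complexes into an algebra under convolution and finds that it resembles an Iwahori–Hecke algebra. We prove that one attribute of Iwahori–Hecke algebras, the $\mathbf a$-function, belongs to every convolution algebra of mixed complexes, even of infinite rank. This brings Deligne's estimates to bear on the representations of $G(\mathbf F_q)$ themselves, and not only on their characters. No knowledge of these representations is needed. The results therefore cover groups such as $GL_N(\mathbf F_q[\epsilon]/(\epsilon^r))$, for which character sheaves in the original sense do not suffice [L5].

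Section 1 collects facts on trace functions. In Section 2 we consider the matrices over $\mathbf F_{q^n}$ defined by a mixed complex on a product of two varieties. We show that their norms have order $q^{an/2}$ for an *integer* $a$. The upper bound holds already for $n=1$, with a uniform constant. For a Hecke algebra one recovers Lusztig's function $\mathbf a$.

In Section 3 we show that the singular values of an average over an irreducible variety in $G$ lie within $Cq^{-1/2}$ of $0$ or of $1$.

In Section 4 we extend Weil's bound to non-abelian characters. Suppose that $G$ is connected, and that $f:V\to G$ is an irreducible curve whose image lies in no coset of a proper closed subgroup. Then every irreducible representation $\rho$ of $G(\mathbf F_q)$ of dimension $>1$ satisfies
$$\Big\|\sum_{x\in V(\mathbf F_q)}\rho(f(x))\Big\|\le C\sqrt q .$$
We also extend Gluck's bound on character ratios to arbitrary algebraic groups: for connected $G$, either $\rho(g)$ is a scalar or $|\operatorname{tr}\rho(g)|\le Cq^{-1/2}\dim\rho$.

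In Section 5 we obtain square-root cancellation in operator norm in every dimension, for generic polynomial phases and for generic complete intersections in $G$.

The constants $C$ are independent of $q$, $p$ and $\rho$, see 1.2. They do depend on the dimension of $G$, and we do not determine their best values. Earlier work is discussed in 2.5, 4.6 and 5.4.

## Contents

1. Trace functions.
2. The $\mathbf a$-function.
3. A dichotomy for singular values.
4. Weil bounds and character ratios.
5. Generic sums.

## 1. Trace functions

**1.1.** We fix a prime $l\ne p$ and an isomorphism $\bar{\mathbf Q}_l\cong\mathbf C$. Varieties are defined over $\mathbf F_q$ and come with a locally closed embedding in a projective space. We write $X_n=X(\mathbf F_{q^n})$. A bounded constructible $\bar{\mathbf Q}_l$-complex $A$ on $X$ has characteristic functions $\chi_{A,n}:X_n\to\mathbf C$, $n\ge1$.

Let $\mathcal T(X)$ be the group of sequences $t=(t_n)_{n\ge1}$ generated by the $\chi_A$ with $A$ mixed (of integer weights). These groups are stable under products, under inverse images and, by the trace formula, under summation over the fibres of a morphism.

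Any $t\in\mathcal T(X)$ can be written as $\sum_A m_A\chi_A$, where $m_A\in\mathbf Z$ and the $A$ are non-isomorphic simple perverse sheaves on $X$. Each such $A$ is pure [BBD, 5.3.4]. If its weight is $w$, the complex conjugate of $\chi_A$ is $\chi_{(\mathfrak DA)(-w)}$, where $\mathfrak D$ is Verdier duality (Gabber; see [K2, 1.8]). Hence $\mathcal T(X)$ is also stable under complex conjugation.

An element of $\mathcal T(\text{point})$ has the form $t_n=\sum_\lambda m_\lambda\lambda^n$. Here the $\lambda$ are distinct, $m_\lambda\in\mathbf Z$, and $|\lambda|$ is an integer power of $q^{1/2}$. Let $\operatorname{wt}(t)$ be the largest $w$ such that $m_\lambda\neq0$ for some $\lambda$ with $|\lambda|=q^{w/2}$. We set $\operatorname{wt}(0)=-\infty$. For $t\ne0$ and $w=\operatorname{wt}(t)$ we have:

(a) *$|t_n|\le(\sum_\lambda|m_\lambda|)\,q^{wn/2}$ for all $n\ge1$;*

(b) *there is $\varepsilon>0$ such that $|t_n|\ge\varepsilon q^{wn/2}$ for all $n$ in an infinite set with bounded gaps;*

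(c) *if $w\le0$, the Cesàro mean of $t_n$ is $m_1$ and that of $|t_n|^2$ is $\sum_{|\lambda|=1}m_\lambda^2$.*

Only (b) needs comment. Let $\zeta_iq^{w/2}$, $i\in[1,r]$, be the $\lambda$ of largest absolute value, with multiplicities $m_i$. Any $r$ consecutive values of $\sum_im_i\zeta_i^n$ are obtained by applying a fixed Vandermonde matrix to a vector $(m_i\zeta_i^n)_i$. The length of that vector does not depend on $n$, so these $r$ values cannot all be small.

**1.2.** We use the quantitative sheaf theory of Sawin, Forey, Fresán and Kowalski [SFFK]. It attaches a number, the *complexity*, to each variety, morphism and complex. Complexity is unchanged by extension of the ground field, and for complexes by shifts and Tate twists. For a variety or a morphism it is bounded in terms of the ambient dimensions and of the number and degrees of the defining polynomials [SFFK, 6.21]. On a point, the complexity $c(A)$ of a complex is the sum of its Betti numbers.

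In any statement below, $C$ denotes a constant which depends only on the ambient dimensions and the complexities of the data in that statement, the group law being included among the data. Its value may change from line to line. The symbols $O(\ )$ and $o(\ )$ refer to $n\to\infty$ with all data fixed, and no uniformity is claimed for them.

By [SFFK, 6.8, 6.15] the following hold, with $C$ independent of the complexes:

- $c(A\otimes B)\le Cc(A)c(B)$;
- each of $c(f^*A)$, $c(f_!A)$, $c(\mathfrak DA)$ is at most $Cc(A)$;
- the complexities of all composition factors of all ${}^pH^iA$ add up to at most $Cc(A)$.

For $t\in\mathcal T(X)$ let $c(t)$ be the minimum of $\sum_ic(A_i)$ over all expressions $t=\sum_i\pm\chi_{A_i}$. We obtain:

(a) *$c(tt')\le Cc(t)c(t')$. Inverse image, summation over fibres and complex conjugation multiply $c(t)$ by at most $C$. On a point, $\sum_\lambda|m_\lambda|\le c(t)$.*

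Together with [D2] this gives the Lang–Weil estimate $\big||X_1|-q^d\big|\le Cq^{d-1/2}$ for $X$ geometrically irreducible of dimension $d$.

**Lemma 1.3.** *Let $t=\sum_Am_A\chi_A$ be as in 1.1, and let $w$ be the largest weight of an $A$ with $m_A\ne0$. Then the sequence $\sum_{x\in X_n}|t_n(x)|^2$ has weight $2w$. In particular its weight is even.*

This is the argument of [L2, 7.4] and [L4, 36.9(g),(h)]. Let $A,B$ be simple perverse sheaves of weights $w_A,w_B$. Then $\sum_x\chi_{A,n}(x)\overline{\chi_{B,n}(x)}$ is the alternating trace of the $n$-th power of Frobenius on the groups
$$H^i_c\big(X\otimes\bar{\mathbf F}_q,\ A\otimes(\mathfrak DB)(-w_B)\big).$$
The $i$-th group has weights $\le i+w_A+w_B$ by [BBD, 5.1.14]. Up to the twist it is dual to the geometric $\operatorname{Ext}^{-i}(A,B)$, so it vanishes for $i>0$. Hence our sequence has weight $\le2w$.

The eigenvalue $q^w$ can occur only when $w_A=w_B=w$ and $i=0$. It then occurs precisely when Frobenius fixes a non-zero geometric homomorphism $A\to B$, that is, when $A=B$. So the multiplicity of $q^w$ is a non-empty sum of positive multiples of the squares $m_A^2$. The lemma follows.

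## 2. The $\mathbf a$-function

**2.1.** An element $K\in\mathcal T(X\times Y)$ is called a *kernel*. We regard $K_n$ as a matrix with rows indexed by $X_n$ and columns by $Y_n$, and we use the standard Hermitian forms. By 1.1, the adjoint $K^*$ of a kernel is a kernel, and so is a product of composable kernels. For $k\ge1$ we set
$$T_k(n)=\operatorname{tr}\big((K_n^*K_n)^k\big)=\sum_s s^{2k},\qquad w_k=\operatorname{wt}(T_k),$$
where $s$ runs over the singular values of $K_n$.

The product of two kernels is obtained by two inverse images, one multiplication and one summation over fibres. These operations take place on varieties which do not depend on $k$. Hence 1.2(a) gives

(a) $c(T_k)\le(Cc(K))^{2k}$, *where $C$ depends only on $X$ and $Y$, and not on $k$.*

**Theorem 2.2.** *Let $K\in\mathcal T(X\times Y)$, $K\ne0$. There is an integer $a=\mathbf a(K)$ with the following properties.*

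(a) *$\|K_n\|\le C\,c(K)\,q^{an/2}$ for all $n\ge1$, where $C$ depends only on $X,Y$.*

(b) *There is $\varepsilon>0$ such that $\|K_n\|\ge\varepsilon q^{an/2}$ for all $n$ in an infinite set with bounded gaps.*

(c) *$2ak\le w_k\le2ak+2\dim Y$ for all $k\ge1$. In particular $a=\lfloor w_k/2k\rfloor$ for any one $k>\dim Y$.*

Since $K_n\ne0$ for some $n$, no $T_k$ is zero. The number $T_k(n)$ is the sum of the squared absolute values of the entries of the alternating product $K_nK_n^*K_n\cdots$ with $k$ factors. That product is a kernel, so by 1.3:

(d) *$w_k$ is even.*

For each $n$ we have $T_{k+1}(n)^2\le T_k(n)T_{k+2}(n)$ by the Cauchy–Schwarz inequality. We also have $T_{k+1}(n)\le T_1(n)T_k(n)$. Applying 1.1(b) to the left sides and 1.1(a) to the right sides, we get
$$w_{k+1}-w_k\le w_{k+2}-w_{k+1},\qquad w_{k+1}-w_k\le w_1 .$$
Thus the differences $w_{k+1}-w_k$ form a non-decreasing sequence of even integers which is bounded above. This sequence is eventually constant, and we denote its final value by $2a$. Then
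$$w_k\le w_1+2a(k-1)\quad\text{for all }k\ge1.$$

Now fix $n$. By 1.1(a) and 2.1(a),
$$\|K_n\|^{2k}\le T_k(n)\le(Cc(K))^{2k}\,q^{(w_1+2a(k-1))n/2}.$$
We take $2k$-th roots and let $k\to\infty$. This proves (a).

Next fix $k$ with $w_{k+1}-w_k=2a$. We have $T_{k+1}(n)\le\|K_n\|^2\,T_k(n)$. Using 1.1(b) for $T_{k+1}$ and 1.1(a) for $T_k$, we obtain (b).

Finally $\|K_n\|^{2k}\le T_k(n)\le|Y_n|\,\|K_n\|^{2k}$, so (c) follows from (a) and (b). The theorem is proved.

We set $\mathbf a(0)=-\infty$. The theorem has the following consequence.

(e) *If $\|K_n\|\to0$ as $n\to\infty$, then $\|K_1\|\le C\,c(K)\,q^{-1/2}$.*

Indeed, (b) forces $\mathbf a(K)\le-1$, and we apply (a) with $n=1$. Thus a qualitative statement about large extensions of $\mathbf F_q$ gives a uniform estimate over $\mathbf F_q$ itself.

**2.3.** For $u\in\mathcal T(G)$ we consider the kernel $K(x,y)=u(xy^{-1})$ on $G\times G$, and we write $\mathbf a(u)=\mathbf a(K)$. For a representation $\rho$ of $G_n$ we set $\rho(u_n)=\sum_{g\in G_n}u_n(g)\rho(g)$.

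The matrix $K_n$ is $\rho(u_n)$ for the regular representation. So it is the direct sum, over the irreducible $\rho$, of $\dim\rho$ copies of $\rho(u_n)$. Let $*$ denote convolution and let $u^*(g)=\overline{u(g^{-1})}$. We have
$$\|K_n\|=\max_\rho\|\rho(u_n)\|,\qquad T_k(n)=|G_n|\cdot(u_n^**u_n)^{*k}(1).\tag a$$

**2.4.** We explain the notation $\mathbf a$. Let $G$ be split, connected and reductive, with flag variety $\mathcal B$ and Weyl group $W$, and put $v=q^{n/2}$. The Hecke algebra of $W$ is realized by kernels on $\mathcal B\times\mathcal B$. Its standard basis element $\tilde T_w$ is $v^{-l(w)}$ times the characteristic function of the orbit indexed by $w$.

Let $(c_w)$ be the Kazhdan–Lusztig basis and write $c_xc_y=\sum_zh_{x,y,z}c_z$. Lusztig's function is $z\mapsto\max_{x,y}\deg_vh_{x,y,z}$, see [L1], [L3]. Let $\tau$ be the trace with $\tau(\tilde T_w)=\delta_{w,1}$, and define $d_z$ by $\tau(c_yd_z)=\delta_{y,z}$. Then $h_{x,y,z}=\tau(c_xc_yd_z)$.

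The $\tilde T_w$ are orthonormal for the form defined by $\tau$, and $c_w-\tilde T_w\to0$ as $v\to\infty$. The norm of $d_z$ is the same in all faithful $*$-representations, so it has the order of $\max_{x,y}|h_{x,y,z}(v)|$. Hence $\mathbf a(d_z)$ is the value of Lusztig's function at $z$.

**2.5.** For an algebra of finite rank, such as the Hecke algebra or the algebras of [L4, §36], the existence of the exponent $a$ is a matter of linear algebra. The content of 2.2 is that finite rank is unnecessary.

Estimating a quantity through its high even powers is the method of Rankin and Deligne [D1], [D2]. The exponential bound 2.1(a) rests entirely on [SFFK]. That Lang–Weil estimates force a gap between two possible orders of magnitude is a principle used by Tao [T] for dense definable graphs and by Bukh [Bu] for counting subgraphs.

## 3. A dichotomy for singular values

**3.1.** In this section the data are:

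- a smooth, geometrically irreducible variety $V$ of dimension $d$;
- a morphism $f:V\to G$;
- a geometrically irreducible lisse sheaf $\mathcal F$ on $V$, pure of weight $0$, for example $\bar{\mathbf Q}_l$.

We write $t=\chi_{\mathcal F}$. For a representation $\rho$ of $G_1$ we set
$$S(\rho)=\sum_{x\in V_1}t_1(x)\rho(f(x)).$$
Define $u\in\mathcal T(G)$ by $u_n(g)=q^{-dn}\sum_{x\in V_n,\,f(x)=g}t_n(x)$, and let $K$ be its kernel as in 2.3. Then $\rho(u_1)=q^{-d}S(\rho)$.

By [D2], both $|V_n|$ and $\sum_x|t_n(x)|^2$ equal $q^{dn}(1+o(1))$. The Cauchy–Schwarz inequality therefore gives

(a) $\|K_n\|\le q^{-dn}\sum_x|t_n(x)|\le1+o(1)$.

Define $\phi_k:V^{2k}\to G$ by
$$\phi_k(x_1,\dots,x_{2k})=f(x_1)^{-1}f(x_2)\cdots f(x_{2k-1})^{-1}f(x_{2k}),$$
and let $Z_k$ be the closure of its image. The $Z_k$ are geometrically irreducible and stable under inversion. They satisfy $1\in Z_k\subset Z_{k+1}$, and $Z_{j+k}$ is the closure of $Z_jZ_k$.

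Let $m=\max(1,\dim G)$. For reasons of dimension, $Z_m=Z_{m+1}=\cdots$. Hence $H:=Z_m$ is a connected closed subgroup of $G$, defined over $\mathbf F_q$. The image of $f$ lies in a coset of $H$.

We show:

(b) *for $k=m^2$ we have $\dim\phi_k^{-1}(1)\le2kd-\dim H$.*

Let $E=V^{2m}$. The map $\phi_m:E\to H$ is dominant. So there is a proper closed subset $E'\subset E$ such that all fibres of $\phi_m$ on $E-E'$ have dimension $\le\dim E-\dim H$. Now
$$\phi_k^{-1}(1)=\{(e_1,\dots,e_m)\in E^m;\ \phi_m(e_1)\cdots\phi_m(e_m)=1\}.$$
On the part where a given $e_i$ lies outside $E'$, the other coordinates determine $\phi_m(e_i)$. That part therefore has dimension $\le m\dim E-\dim H$. The remaining part lies in $E'^m$, whose dimension is at most $m\dim E-m\le m\dim E-\dim H$. This proves (b). (Compare the flatness of convolution powers in [GH].)

The function $u_n^**u_n$ is supported on $H_n$. Let $M_n$ be the operator by which it acts in the regular representation of $H_n$. Then $K_n^*K_n$ is a direct sum of $[G_n:H_n]$ copies of $M_n$. In particular $M_n$ is positive semidefinite.

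**Theorem 3.2.** (a) *Let $\rho$ be any representation of $G_1$. Every singular value $s$ of $q^{-d}S(\rho)$ satisfies $s\le Cq^{-1/2}$ or $|s-1|\le Cq^{-1/2}$.*

(b) *If $H=G^0$, then $M_1$ has at most $C$ eigenvalues greater than $1/4$, counted with multiplicity.*

Let $U_k(n)=\operatorname{tr}(M_n^k)=|H_n|(u_n^**u_n)^{*k}(1)$. Then $U_k\in\mathcal T(\text{point})$ and
$$0\le U_k(n)\le|H_n|\,q^{-2kdn}\,(\operatorname{rank}\mathcal F)^{2k}\,|\phi_k^{-1}(1)_n|.$$
By 3.1(b), $U_k$ is bounded for $k=m^2$. By 3.1(a) we have $U_{k+1}(n)\le(1+o(1))U_k(n)$. Hence $\operatorname{wt}(U_k)\le0$ for all $k\ge m^2$.

By 1.1(c), the Cesàro means of these $U_k$ are integers. They are non-negative and do not increase with $k$, so they are eventually constant. For large $k$, the sequence
$$R(n)=U_k(n)-2U_{k+1}(n)+U_{k+2}(n)=\operatorname{tr}\big(M_n^k(1-M_n)^2\big)$$
is therefore bounded and non-negative, with Cesàro mean $0$. Then $R(n)^2$ also has mean $0$. By 1.1(c) we get $\operatorname{wt}(R)<0$, so $R(n)\to0$.

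It follows that $y^k(1-y)^2\to0$ uniformly over the eigenvalues $y$ of $M_n$. These eigenvalues are bounded, so $y(1-y)^2\to0$ uniformly as well. Consider the kernel
$$K'=K-KK^*K .$$
The singular values of $K'_n$ are the numbers $s|1-s^2|$, where $s$ is a singular value of $K_n$. We have just shown that $\|K'_n\|\to0$. Hence

(c) $\mathbf a(K')\le-1$.

By 1.2(a) we have $c(K')\le C$. So 2.2(e) shows that every singular value $s$ of $K_1$ satisfies $s|1-s^2|\le Cq^{-1/2}$. Separating the cases $s\le1/2$ and $s>1/2$, we obtain (a).

Assume now that $H=G^0$, and take $k=m^2$. The index $[G_n:H_n]$ is bounded, so the sequence $T_k$ attached to $K$ is bounded and $w_k\le0$. By 1.1(a) and 2.1(a), $U_k(1)\le T_k(1)\le C$. Each eigenvalue greater than $1/4$ contributes at least $4^{-k}$ to $U_k(1)$. This gives (b) and completes the proof.

## 4. Weil bounds and character ratios

**4.1.** We show:

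(a) *if $G$ is connected and $\rho$ is an irreducible representation of $G_1$ with $\dim\rho>1$, then $\dim\rho\ge q^{1/2}/C$.*

We apply 3.2(a) to the group $G\times G$, with $V=G$, $f(g)=(g,g^{-1})$, $\mathcal F=\bar{\mathbf Q}_l$ and the representation $\rho\boxtimes\rho$. By the Schur relations,
$$\sum_{g\in G_1}\rho(g)\otimes\rho(g^{-1})=\frac{|G_1|}{\dim\rho}\,\sigma,$$
where $\sigma$ interchanges the two factors. Hence $q^{-\dim G}|G_1|/\dim\rho$ is within $Cq^{-1/2}$ of $0$ or of $1$.

We have $\big|q^{-\dim G}|G_1|-1\big|\le Cq^{-1/2}$ and $\dim\rho\ge2$. So the second alternative is impossible once $q$ exceeds a constant $C$, and the first gives (a). For smaller $q$, (a) holds after enlarging the constant.

**Theorem 4.2.** *Let $V,f,\mathcal F$ be as in 3.1. Assume that the image of $f$ lies in no coset of a closed subgroup of dimension less than $\dim G$. Let $\rho$ be a representation of $G(\mathbf F_q)$ which contains no line stable under $G^0(\mathbf F_q)$. Then*
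$$\Big\|\sum_{x\in V(\mathbf F_q)}t_1(x)\,\rho(f(x))\Big\|\le Cq^{d-1/2}.$$
*If $G$ is connected, the same bound holds for all but at most $C$ of the one-dimensional representations of $G(\mathbf F_q)$.*

The assumption on $f$ implies that $H=G^0$. Suppose that $q^{-d}S(\rho)$ has a singular value greater than $1/2$. Its square is an eigenvalue of $u_1^**u_1$ on some irreducible constituent $\eta$ of the restriction of $\rho$ to $G^0_1$. It is then an eigenvalue of $M_1$ of multiplicity at least $\dim\eta$.

By 3.2(b) we have $\dim\eta\le C$. By assumption $\dim\eta>1$, so 4.1(a) gives $q\le C$. Thus, once $q$ exceeds a constant, all singular values of $q^{-d}S(\rho)$ are at most $1/2$, and by 3.2(a) they are at most $Cq^{-1/2}$. For the remaining $q$, the trivial bound $\|S(\rho)\|\le Cq^d$ suffices.

The last assertion follows in the same way from 3.2(a),(b). The theorem is proved.

**4.3.** Let $G$ be semisimple and simply connected, and let $q\ge4$. Then $G_1$ is perfect. Let $f:V\to G$ be a curve as in 4.2. The Cayley graph of $G_1$ defined by the elements $f(x)^{\pm1}$, $x\in V_1$, has degree $\Delta=2|V_1|$, which is about $2q$. By 4.2, all its non-trivial eigenvalues have absolute value at most $C\sqrt q$.

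This is the Ramanujan bound up to a constant factor. When $f$ is injective, the Plancherel formula shows that the exponent $1/2$ cannot be lowered.

For example, there is an absolute constant $C$ such that
$$\Big\|\sum_{x\in\mathbf F_q}\rho\begin{pmatrix}1+x^2&x\\x&1\end{pmatrix}\Big\|\le C\sqrt q$$
for all $q$ and all non-trivial irreducible representations $\rho$ of $SL_2(\mathbf F_q)$. Indeed, this curve passes through $1$ and its points have no common eigenvector, so it lies in no proper connected subgroup.

**Theorem 4.4.** *Let $\rho$ be a representation of $G(\mathbf F_q)$ whose restriction to $G^0(\mathbf F_q)$ is irreducible, and let $\chi$ be its character. For any $g\in G(\mathbf F_q)$, either $\rho(g)$ is a scalar or*
$$|\chi(g)|\le Cq^{-1/2}\chi(1).$$
*Here $C$ depends only on the ambient dimension and the complexity of $G$ and its group law.*

Let $r(g)=|\chi(g)|/\chi(1)$. We apply 3.2(a) with $V=G^0$, $f(x)=xgx^{-1}$ and $\mathcal F=\bar{\mathbf Q}_l$. The complexity of $f$ is bounded independently of $g$. By Schur's lemma, $S(\rho)$ is the scalar $|G_1^0|\chi(g)/\chi(1)$. Hence, with $\eta=Cq^{-1/2}$, we have

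(a) *for every $g\in G_1$, either $r(g)\le\eta$ or $r(g)\ge1-\eta$.*

We may assume that $\eta<1/5$, since otherwise the theorem holds with $5C$ in place of $C$. Let $N=\{g\in G_1;\ r(g)\ge1-\eta\}$.

For the norm $\|A\|_2=(\operatorname{tr}(A^*A)/\chi(1))^{1/2}$ we have $\min_{|z|=1}\|\rho(g)-z\|_2^2=2-2r(g)$. The triangle inequality gives
$$\sqrt{1-r(gh)}\le\sqrt{1-r(g)}+\sqrt{1-r(h)} .$$
So for $g,h\in N$ we have $r(gh)\ge1-4\eta>\eta$, and $gh\in N$ by (a). Thus $N$ is a subgroup of $G_1$, and it is clearly normal.

By Clifford's theorem, $\chi|_N=e(\theta_1+\dots+\theta_j)$, where the $\theta_i$ are distinct irreducible characters of the same degree. The mean of $r^2$ over $N$ is therefore $1/(j\,\theta_1(1)^2)$. This mean exceeds $(4/5)^2>1/2$. Hence $j=\theta_1(1)=1$, so $N$ acts by scalars. The theorem is proved.

The exponent $-1/2$ is attained by the characters of degree $(q\pm1)/2$ of $SL_2(\mathbf F_q)$, $q$ odd, at unipotent elements. It follows that for $d>1$ the exponent in 4.2 cannot be lowered in general either.

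**4.5.** Assume that $G$ is connected of positive dimension and that $V$ is a curve as in 4.2. Let $\mu_n$ be the probability distribution of the singular values of $q^{n/2}K_n$. Equivalently, $\mu_n$ is the distribution of the singular values of $q^{-n/2}\sum_{x\in V_n}t_n(x)\rho(f(x))$, with $\rho$ distributed by the Plancherel measure of $G_n$. We show:

(a) *the Cesàro means of the $\mu_n$ converge weakly to a probability measure with compact support whose even moments are integers.*

Let $\mu'_n$ be the analogous distribution for $q^{n/2}K'_n$, with $K'$ as in 3.2. By 3.2(c) and 2.2(a), the $\mu_n'$ are supported in a fixed interval.

By 2.2(c), the sequence $q^{(k-\dim G)n}\operatorname{tr}((K_n'^*K'_n)^k)$ has weight $\le0$. By 1.1(c), its Cesàro mean is an integer. Up to a factor $1+o(1)$, this sequence is the $2k$-th moment of $\mu'_n$. Hence (a) holds for the $\mu'_n$.

Now apply 3.2 over $\mathbf F_{q^n}$. All but a bounded number of the singular values $s$ of $K_n$ satisfy $s\le Cq^{-n/2}$. For these, $q^{n/2}s$ and $q^{n/2}s|1-s^2|$ differ by $o(1)$. Since $|G_n|\to\infty$, (a) follows.

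**4.6.** For commutative $G$, the bound in 4.2 is due to Weil [W] and Deligne [D2]. In that case the distribution of the sums is described, more precisely than in 4.5, by Katz [K3] and by Forey, Fresán and Kowalski [FFK]; see also [Z].

For non-commutative $G$, square-root bounds have been proved in cases where the eigenvalues can be written as classical character sums, for instance for certain Cayley graphs attached to $PGL_2$ [K1], [LM]. For a general curve, the Lang–Weil estimate applied to a fixed convolution power gives a saving $q^{-\delta}$, with $\delta$ depending on $\dim G$; compare [T]. The step that raises $\delta$ to $1/2$ is 2.2(e).

For groups of Lie type, 4.1(a) is a weak form of the bounds of Landazuri and Seitz [LS], and 4.4 is due to Gluck [Gl]. Gluck uses the character theory of those groups and obtains a constant independent of the rank, which our method does not give.

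## 5. Generic sums

**Proposition 5.1.** *Let $P$ be an affine space and let $u\in\mathcal T(P\times G)$. Let $w\in\mathbf Z$, $r\ge1$ and $k=\dim G+r$. For $s\in P_n$ let $u^s_n=u_n(s,\cdot)$ and*
$$\tau_n(s)=|G_n|\cdot\big((u_n^s)^**u_n^s\big)^{*k}(1).$$
*Assume that the mean of $\tau_n$ over $P_n$ is $O(q^{(kw+\dim G)n})$. Then there is a closed subvariety $P'\subset P$ of codimension $\ge r$ such that*
$$\|\rho(u^s_n)\|\le Cq^{wn/2}$$
*for all $n\ge1$, all $s\in P_n-P'_n$ and all representations $\rho$ of $G_n$.*

We have $\tau\in\mathcal T(P)$, and $\tau\ge0$ by 2.3(a). We partition $P$ into finitely many smooth, connected, locally closed subvarieties $Z$ with the following property. On each $Z$, the element $\tau$ is a combination, with non-zero integer coefficients, of the characteristic functions of distinct simple lisse sheaves. These sheaves are pure [D2, 3.4.1]. Let $P'$ be the closure of the union of those $Z$ which have codimension $\ge r$.

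Let $Z$ have codimension $<r$. If $\tau$ vanishes on $Z$, then $u_n^s=0$ for $s\in Z_n$ and there is nothing to prove. Otherwise let $\omega$ be the largest weight of the lisse sheaves which occur on $Z$. Then $\tau_n=O(q^{\omega n/2})$ uniformly on $Z_n$.

By 1.3, the sequence $\sum_{s\in Z_n}\tau_n(s)^2$ has weight $2(\omega+\dim Z)$. Since $\tau_n\ge0$, it follows that for some $\varepsilon>0$ and infinitely many $n$,
$$\sum_{s\in Z_n}\tau_n(s)\ \ge\ \frac{\sum_{s\in Z_n}\tau_n(s)^2}{\max_{s\in Z_n}\tau_n(s)}\ \ge\ \varepsilon\, q^{(\omega/2+\dim Z)n}.$$
Comparing this with our assumption, we obtain
$$\omega/2\le kw+\dim G+\operatorname{codim}Z<k(w+1).$$

Now let $s\in Z_n$. The functions $u^s_{nj}$, $j\ge1$, form an element $u^s$ of $\mathcal T(G)$ over the ground field $\mathbf F_{q^n}$. Its complexity is at most $C$. By 2.3(a), its sequence $T_k$ is $j\mapsto\tau_{nj}(s)$, which has weight $\le\omega$.

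By 2.2(c) we have $\mathbf a(u^s)\le\omega/2k<w+1$. Since $\mathbf a(u^s)$ is an integer or $-\infty$, it is at most $w$. Now 2.2(a) gives the required bound. The proposition is proved.

For $r=1$ we can take for the open stratum the set where the complexes defining $\tau$ are lisse. The degree of its complement is at most $C$ by [SFFK, 6.23]. Hence:

(a) *for $r=1$, the bound of 5.1 fails for a proportion at most $C/q$ of the $s\in P(\mathbf F_q)$.*

**Theorem 5.2.** *Let $V\subset\mathbf A^N$ be a variety of dimension $d$, let $f:V\to G$ be any morphism, and let $t=\chi_{\mathcal F}$ for a lisse sheaf $\mathcal F$ on $V$ which is pure of weight $0$. Let $\psi$ be a non-trivial additive character of $\mathbf F_q$, and let $\psi_n$ be its composition with the trace from $\mathbf F_{q^n}$. Let $P$ be the space of polynomials of degree $\le e$ on $\mathbf A^N$, where $e\ge2(\dim G+r)-1$.*

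*There is a closed subvariety $P'\subset P$ of codimension $\ge r$ such that*
$$\Big\|\sum_{x\in V_n}t_n(x)\,\psi_n(s(x))\,\rho(f(x))\Big\|\le Cq^{dn/2}$$
*for all $n\ge1$, all $s\in P_n-P'_n$ and all representations $\rho$ of $G_n$.*

We apply 5.1 with $w=d$ and
$$u_n(s,g)=\sum_{x\in V_n,\ f(x)=g}t_n(x)\psi_n(s(x)).$$
The complexity of the Artin–Schreier sheaf is bounded independently of $p$ and $\psi$ [SFFK, 7.5], so $c(u)\le C$.

The number $\tau_n(s)/|G_n|$ is a sum over certain tuples $(x_1,\dots,x_{2k})\in V_n^{2k}$, the set of tuples being independent of $s$. The term of such a tuple is $\psi_n(\sum_i(-1)^is(x_i))$ times a number which is independent of $s$ and has absolute value $\prod_i|t_n(x_i)|$.

Since $e\ge2k-1$, the values of a random $s\in P_n$ at up to $2k$ distinct points are independent and uniformly distributed. So a term has mean $0$ if some point occurs exactly once in its tuple.

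The remaining tuples define partitions $\pi$ of $[1,2k]$ with all blocks of size $\ge2$. For $j\ge2$ we have $\sum_x|t_n(x)|^j\le(\sum_x|t_n(x)|^2)^{j/2}$. Hence the mean of $\tau_n$ is at most
$$|G_n|\sum_\pi\prod_{B\in\pi}\sum_{x\in V_n}|t_n(x)|^{|B|}=O\big(q^{(\dim G+kd)n}\big).$$
The assumption of 5.1 is satisfied, and the theorem follows.

**Theorem 5.3.** *Assume that $G$ is connected and is a closed subvariety of $\mathbf A^N$. Let $1\le b<\dim G$ and $d=\dim G-b$. Let $P$ be the space of $b$-tuples of polynomials of degree $\le e$ on $\mathbf A^N$, where $e\ge2(\dim G+r)-1$. For $s\in P$ let $V^s$ be the set of common zeros of $s$ in $G$.*

*There is a closed subvariety $P'\subset P$ of codimension $\ge r$ such that, for all $n\ge1$ and all $s\in P_n-P'_n$, we have $\big||V^s_n|-q^{-bn}|G_n|\big|\le Cq^{dn/2}$ and*
$$\Big\|\sum_{g\in V^s_n}\rho(g)\Big\|\le Cq^{dn/2}$$
*for every non-trivial irreducible representation $\rho$ of $G_n$.*

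Let $u_n(s,g)=1-q^{-bn}$ if $s(g)=0$, and $u_n(s,g)=-q^{-bn}$ otherwise. This defines an element of $\mathcal T(P\times G)$.

For random $s\in P_n$, the values $u_n(s,g)$ at up to $2k$ distinct points $g$ are independent and have mean $0$. For $j\ge2$, their $j$-th absolute moments are at most $q^{-bn}$. As in 5.2, only partitions $\pi$ with all blocks of size $\ge2$ contribute to the mean of $\tau_n$, and such a partition has at most $k$ blocks. So this mean is at most
$$|G_n|\sum_\pi\big(|G_n|\,q^{-bn}\big)^{|\pi|}=O\big(q^{(\dim G+kd)n}\big).$$

We now apply 5.1 with $w=d$. The trivial representation gives the first inequality. In any other irreducible representation a constant function acts as $0$, and we get the second. The theorem is proved.

**5.4.** For the trivial group, 5.2 is a generic form of Deligne's estimate [D1, 8.4]. For commutative groups it is related to the stratification theorems of [KL] and [FFK].

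For a random set of $\Delta$ elements of a finite group $\Gamma$, the theorem of Alon and Roichman [AR] bounds the non-trivial eigenvalues of the Cayley graph by a constant times $(\Delta\log|\Gamma|)^{1/2}$. Theorem 5.3 has no logarithm. With 5.1(a), it gives Cayley graphs of degree about $2q^d$ and with non-trivial eigenvalues at most $Cq^{d/2}$ in absolute value. This applies to every connected affine $G$, every $d\in[1,\dim G-1]$ and every $q\ge C$, prime fields included.

The use of random polynomials to imitate independent variables follows [Bu]. Averaging controls only one moment, and the integrality of $\mathbf a$ turns this into the exact exponent.
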